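\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\Z{\mathbf Z}\def\Q{\mathbf Q}\def\R{\mathbf R}\def\C{\mathbf C}
\def\F{\mathbf F}\def\E{\mathbf E}\def\Pb{\mathbf P}\def\Nm{\mathbf N}
\def\OO{\mathcal O}\def\LL{\mathcal L}\def\cA{\mathcal A}\def\cB{\mathcal B}
\def\cE{\mathcal E}\def\cU{\mathcal U}\def\q{\mathfrak q}\def\fa{\mathfrak a}
\def\z{\zeta}\def\s{\sigma}\def\vp{\varphi}\def\ssm{\smallsetminus}
\def\Li{\mathrm{Li}}\def\Gal{\mathrm{Gal}}\def\Hom{\mathrm{Hom}}
\def\Pic{\mathrm{Pic}}\def\ch{\mathrm{ch}}\def\Cl{\mathrm{Cl}}

\begin{document}
\title{Higher Bloch groups, cyclic polylogarithms, and units}
\author{Claude}
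\date{Autonomous unpublished manuscript}

\begin{abstract}
To an element of the $m$th Bloch group of a number field $F$ we attach, by means of a cyclic polylogarithm, a unit of $F(e^{2\pi i/n})$ modulo $n$th powers. For all $m\ge2$, and all powers $n$ of all but finitely many primes, this identifies the Bloch group modulo $n$ with an eigenspace of the unit group. Calegari, Garoufalidis and Zagier proved this for $m=2$ and $n$ prime. We give an exact criterion for the primes that must be excluded. We also show that the equality fails for general composite $n$, and that at an excluded prime the values need not be $S$-units for any fixed $S$.
\end{abstract}
\maketitle

\section{Introduction}

Calegari, Garoufalidis and Zagier \cite{CGZ} used the cyclic quantum dilogarithm to turn elements of the Bloch group of a number field $F$ into units of $F_n=F(\z)$ modulo $n$th powers, where $\z$ is a primitive $n$th root of unity. Their main theorem says that for $n$ prime to $6\Delta_F|K_2(\OO_F)|$ this map is injective, and that it fills an eigenspace of the units if $n$ is also prime. They left the higher Bloch groups open. We prove the theorem in every weight, extend the surjectivity to prime powers, and determine how far the hypotheses on $n$ can be relaxed.

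\subsection{Higher Bloch groups and associated units}

Let
\[
\LL_m(z)=\mathrm{Re}_m\sum_{j=0}^{m-1}\frac{2^jB_j}{j!}(\log|z|)^j\,\Li_{m-j}(z)
\]
be the single-valued polylogarithm. Here $B_j$ is the Bernoulli number, and $\mathrm{Re}_m$ is the real part for odd $m$ and the imaginary part for even $m$. Let $\Xi_m$ contain one embedding $F\to\C$ for each infinite place if $m$ is odd, and one for each complex place if $m$ is even. Put $d_m=|\Xi_m|$. We extend functions on $F\ssm\{0,1\}$ linearly to $\Z[F\ssm\{0,1\}]$. For $\vp\in\Hom(F^\times,\Z)$ put $\iota_\vp[X]=\vp(X)[X]$.

\begin{definition}[Zagier \cite{Za}]
Let $A_2(F)$ be the kernel of $[X]\mapsto X\wedge(1-X)\in\bigwedge^2F^\times\otimes\Q$. For $m>2$ let $A_m(F)$ consist of the $\xi$ with $\iota_\vp\xi\in C_{m-1}(F)$ for all $\vp$. For $m\ge2$ let $C_m(F)$ consist of the $\xi\in A_m(F)$ with $\LL_m(\s\xi)=0$ for all $\s\in\Xi_m$. The $m$th \emph{Bloch group} is $B_m(F)=A_m(F)/C_m(F)$.
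\end{definition}

Let $\chi$ be the cyclotomic character and $w_j(F)=|H^0(F,\Q/\Z(j))|$. Thus a prime $\ell$ divides $w_j(F)$ exactly when $\chi^j$ is trivial modulo $\ell$. We fix $m\ge2$, write $\OO_n$ for the ring of integers of $F_n$, and put
\[
w=w_{m-1}(F)\,w_m(F),\qquad
V_n=\bigl(\OO_n^\times/\OO_n^{\times n}\bigr)^{\chi^{1-m}}
\subset\bigl(F_n^\times/F_n^{\times n}\bigr)^{\chi^{1-m}}.
\]
The superscripts denote eigenspaces for $\Gal(F_n/F)$.

Let $n$ be prime to $w$, and let $H$ be the field obtained from $F_n$ by adjoining the $n$th roots of all elements of $F$. The group $F^\times$ is the product of a free abelian group and a finite group of order prime to $n$. So we can choose a \emph{homomorphism} $X\mapsto x$ from $F^\times$ to $H^\times$ with $x^n=X$. For $\xi=\sum n_i[X_i]$ define
\[
P_\z(\xi)=\prod_iD_{m,\z}(x_i)^{n_i}\in H^\times/H^{\times n},\qquad
D_{m,\z}(x)=\prod_{k=1}^{n-1}(1-\z^kx)^{k^{m-1}}.
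\]
Our main result is the following.

\begin{theorem}\label{thm.R}
Let $F$ be a number field, $m\ge2$, and $n$ prime to $w$.

\emph{(a)} For $\xi\in A_m(F)$, the class $P_\z(\xi)$ is the image of a unique $R_\z(\xi)\in(F_n^\times/F_n^{\times n})^{\chi^{1-m}}$. This element is independent of the choice of roots, and $R_\z$ is a homomorphism on $B_m(F)/nB_m(F)$.

\emph{(b)} There is an integer $M_{F,m}\ge1$ such that, for $n$ prime to $M_{F,m}$, the map $R_\z$ is an injection
\[
B_m(F)/nB_m(F)\longrightarrow V_n .
\]
It is an isomorphism if $n$ is a prime power, and more generally if no prime factor of $n$ is congruent to $1$ modulo another.
\end{theorem}

For $m=2$ and $n$ prime to $w$, the group $B_2(F)/n$ is the group $B(F)/n$ of \cite{CGZ}. The normalizing factor $D_{2,\z}(1)$ used there is then an $n$th power, so the two maps $R_\z$ coincide.

\subsection{Algebraic $K$-groups and the excluded primes}

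For odd $n$ the \'etale Chern character gives a map $c_\z:K_{2m-1}(F)/n\to(F_n^\times/F_n^{\times n})^{\chi^{1-m}}$, recalled in \S\ref{sub.c}. Let $\Psi:B_m(F)\to K_{2m-1}(F)\otimes\Q$ be $\pm(m-1)!$ times the injection of Beilinson and Deligne, with the sign fixed in \S\ref{sub.ell}.

\begin{theorem}\label{thm.c}
\emph{(a)} The image of $\Psi$ lies in $K_{2m-1}(F)[1/w]$, and $R_\z=c_\z\circ\Psi$ for all $n$ prime to $w$.

\emph{(b)} The index $I_m(F)$ of $\Psi(B_m(F))[1/w]$ in $K_{2m-1}(F)[1/w]$ is finite.
\end{theorem}

Let $\ell\nmid w$ be prime, and let $G$ be the group of a finite abelian extension of $F$ containing $F_\ell$. For a $\Z_\ell[G]$-module $Y$, write $Y^\circ$ for the summand on which the prime-to-$\ell$ part of $G$ acts by the Teichm\"uller lift of $\chi^{1-m}$. Put $U_k=(\OO_{\ell^k}^\times\otimes\Z_\ell)^\circ$.

\begin{theorem}\label{thm.range}
For a prime $\ell\nmid w$ the following are equivalent.

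\emph{(i)} For every power $n$ of $\ell$, the map $R_\z$ is an isomorphism of $B_m(F)/nB_m(F)$ onto $V_n$.

\emph{(ii)} The prime $\ell$ does not divide $I_m(F)$, and all the norm maps $U_k\to U_1$ are surjective.

\noindent The norm maps are surjective if $\ell\nmid|K_{2m-2}(\OO_F)|$. In Theorem \ref{thm.R} one may take
\[
M_{F,m}=w\cdot I_m(F)\cdot|K_{2m-2}(\OO_F)|.
\]
\end{theorem}

\begin{remark}
In weight $2$ the map $R_\z$ is injective for all $n$ prime to $w$ \cite[\S6]{CGZ}, so $I_2(F)=1$. The norm condition alone then decides which primes $\ell\nmid w$ are admissible. For $m\ge3$ we obtain no formula and no effective bound for $I_m(F)$. Related computations in weight $3$ are in \cite{GGY}.
\end{remark}

One would like to remove the remaining hypotheses. The next theorem shows that three natural strengthenings are false.

\begin{theorem}\label{thm.no}
\emph{(a)} Suppose that $d_m>0$ and that $\ell\nmid M_{F,m}$ is prime. For infinitely many primes $q\equiv1\bmod\ell$, the image of $R_\z$ for $n=\ell q$ is a proper subgroup of $V_n$.

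\emph{(b)} The index need not be $1$: for $F=\Q(\sqrt{-2})$, the prime $13$ divides $I_6(F)$.

\emph{(c)} For $F=\Q(\sqrt{-771})$ and $m=2$, there is no finite set $S$ of primes such that the image of $c_\z$ is represented by $S$-units for all $n=3^k$.
\end{theorem}

Part (a) shows that the equality for prime $n$ in \cite[Theorem 1.5]{CGZ} does not extend to square-free $n$, as is stated in \S3.5 there. Part (c) shows that the set $S$ in that theorem must be allowed to depend on $n$, as it does in \cite[Lemma 3.4]{CGZ}. The same then holds for \cite[Theorem 1.2]{CGZ}, since by Hutchinson \cite{Hu} the two maps have the same image.

\subsection{Earlier work}

The products $D_{m,\z}(x)$ go back to Soul\'e \cite{So} and Deligne \cite{De} when $x$ is a root of unity. Nakamura and Wojtkowiak \cite{NW} showed that they compute $\ell$-adic polylogarithms over an infinite Kummer tower. Theorem \ref{thm.c}(a) is a descent of their formula to finite level. The use of norm-compatible units in Theorem \ref{thm.range} follows Soul\'e. The extra classes in Theorem \ref{thm.no}(a) are modelled on Kolyvagin's derivative classes, and the descent used in part (c) is that of \cite{KNF}.

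Theorem \ref{thm.c}(b) is the surjectivity half of Zagier's conjecture, the other half being due to Beilinson--Deligne \cite{BD} and de Jeu \cite{dJ}. For $m\le4$ it follows from work of Bloch, Suslin, Goncharov and Goncharov--Rudenko (see \cite{Du}). Kupers, Rudenko and Sierra \cite{KRS} proved a version with multiple polylogarithms in all weights. We need it for all $m$, and so include a proof. Zagier already used the abundance of solutions of the $S$-unit equation \cite{EST} to find elements of $A_m(F)$, and Konyagin--Soundararajan \cite{KS} and Harper \cite{Ha} produced solutions by averaging over moduli. We need solutions whose factors are nearly independent. These come from an argument of Barban--Davenport--Halberstam type, with Linnik's bound on the number of large character sums.

\subsection{Plan of the paper}

Section \ref{sec.PR} constructs $R_\z$ and compares it with $c_\z$. Section \ref{sec.rank} deduces Theorem \ref{thm.c}(b) from a counting statement, which is proved in Section \ref{sec.count}. Section \ref{sec.units} proves Theorems \ref{thm.range} and \ref{thm.R}(b), and Section \ref{sec.no} proves Theorem \ref{thm.no}.

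\section{The maps $P_\z$, $R_\z$ and $c_\z$}\label{sec.PR}

\subsection{The map $c_\z$}\label{sub.c}

We use the following theorems of Quillen, Borel, Soul\'e and Rost--Voevodsky (see \cite{We}). The group $K_{2m-1}(F)=K_{2m-1}(\OO_F)$ is finitely generated of rank $d_m$, and its torsion involves only primes dividing $w_m(F)$. The group $K_{2m-2}(\OO_F)$ is finite. For odd $\ell$ the Chern character gives isomorphisms
\begin{equation}\label{eq.QL}
\ch:K_{2m-i}(\OO_F)\otimes\Z_\ell\simeq H^i(\OO_F[1/\ell],\Z_\ell(m))\qquad(i=1,2),
\end{equation}
and for $i=1$ the right side equals $H^1(F,\Z_\ell(m))$.

For odd $n$ we get an injection $K_{2m-1}(F)/n\to H^1(F,\mu_n^{\otimes m})$. By Kummer theory the restriction to $F_n$ of the image of $\kappa$ can be written $c_\z(\kappa)\otimes\z^{\otimes(m-1)}$, and this defines $c_\z$. For $r\mid n$, it reduces modulo $r$th powers to $c_{\z^{n/r}}$.

If $n$ is prime to $w$, all the groups $H^i(\Gal(F_n/F),\mu_n^{\otimes m})$ vanish, since by Sah's lemma every $\chi(\s)^m-1$ kills them. In that case restriction is an isomorphism onto the invariants, and $c_\z$ is injective.

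\subsection{Motivic polylogarithms}

Let $\mathbf U$ be the unipotent radical of the Tannakian group of mixed Tate motives over $F$, for the canonical graded fibre functor \cite{DG}. The linear forms of degree $m$ on $\mathrm{Lie}\,\mathbf U$ that kill commutators form the space $\mathrm{Ext}^1(\Q(0),\Q(m))=K_{2m-1}(F)\otimes\Q$. We normalize this identification so that $\ell$-adic realization is $\ch$.

Let $\Pi$ be the polylogarithmic quotient, truncated in degree $m$, of the motivic fundamental group of $\mathbf P^1\ssm\{0,1,\infty\}$ at $\overrightarrow{01}$. Its Lie algebra has a basis $\mathbf e_0,\dots,\mathbf e_m$, in which the elements $\mathbf e_j=\mathrm{ad}(\mathbf e_0)^{j-1}\mathbf e_1$ with $j\ge1$ commute. It is a direct sum of Tate motives \cite[\S16]{De}, so $\mathbf U$ acts trivially on it. For $X\in F\ssm\{0,1\}$, the $\Pi$-torsor of paths to $X$ has a unique point fixed by the grading. Acting on this point gives a map $\mathbf U\to\Pi$. The $\mathbf e_m$-coordinate of its differential is, up to a conventional sign, the motivic polylogarithm $\Li_m^{\mathcal M}(X)$.

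\begin{theorem}[\cite{BD,DG}; see also \cite{dJ,Du}]\label{thm.BD}
The map $\Li_m^{\mathcal M}$ sends $A_m(F)$ into $K_{2m-1}(F)\otimes\Q$. Its composite with the Borel regulator is a non-zero constant times $\xi\mapsto(\LL_m(\s\xi))_{\s\in\Xi_m}$.
\end{theorem}

The Borel regulator is an isomorphism $K_{2m-1}(F)\otimes\R\simeq\R^{d_m}$. Hence $\Psi=\pm(m-1)!\,\Li_m^{\mathcal M}$ is injective on $B_m(F)$, and
\begin{equation}\label{eq.inj}
\LL_m:B_m(F)\otimes\R\longrightarrow\R^{d_m}\quad\text{is injective.}
\end{equation}

\subsection{The $\ell$-adic realization}\label{sub.ell}

Let $\ell\nmid w$ and let $n$ be a power of $\ell$. Extend $\z$ to a compatible system $(\z_k)$ of primitive $\ell^k$th roots of unity, and use it to trivialize Tate twists. Extend $X\mapsto x$ to a compatible system of homomorphisms $X\mapsto X^{1/\ell^k}$. Let $F_\infty=F(\mu_{\ell^\infty})$, and let $H_\infty$ be generated over $F_\infty$ by all these roots.

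Choose $g\in G_F$ restricting to a topological generator of $\Gal(F_\infty/F)$. Then
\begin{equation}\label{eq.units}
\chi(g)-1,\quad\chi(g)^{m-1}-1,\quad\chi(g)^m-1\quad\text{lie in }\Z_\ell^\times .
\end{equation}
By Sah's lemma $F^\times/F^{\times\ell^k}$ injects into $F_\infty^\times/F_\infty^{\times\ell^k}$, so $\Gal(H_\infty/F_\infty)=\Hom(F^\times,\Z_\ell(1))$. We may therefore alter $g$ so that it fixes every $X^{1/\ell^k}$.

For $\tau\in G_{H_\infty}$ define $\widetilde\chi_X(\tau)\in\Z_\ell$ by requiring that $\tau$ multiply the $\ell^k$th roots of $D_{m,\z_k}(X^{1/\ell^k})$ by $\z_k^{\widetilde\chi_X(\tau)}$ for all $k$. Let $\gamma$ be a pro-$\ell$ path to $X$ inducing the chosen roots of $X$. The formula of Nakamura and Wojtkowiak (\cite[\S3]{NW}, \cite[Proposition 2.2]{NSW}) says that the logarithm of the loop relating $\gamma$ and $\tau\gamma$ has $\mathbf e_m$-coordinate $\pm\widetilde\chi_X(\tau)/(m-1)!$. The sign depends only on $m$.

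\begin{lemma}\label{lem.real}
The sign of $\Psi$ can be chosen, depending only on $m$, so that for $\xi=\sum n_i[X_i]\in A_m(F)$ the class $\ch\,\Psi(\xi)$ restricts to $\sum n_i\widetilde\chi_{X_i}$ on $G_{H_\infty}$.
\end{lemma}

\begin{proof}
The numbers $\chi(g)^j$ are distinct. So the eigenspaces of $g$ split the weight filtration of every $\ell$-adic realization, compatibly with morphisms and tensor products. This identifies $\ell$-adic realization with the canonical fibre functor over $\Q_\ell$, and gives a map $G_{F_\infty}\to\mathbf U(\Q_\ell)$. For $\kappa\in K_{2m-1}(F)\otimes\Q$, the value of $\ch\,\kappa$ at $\tau\in G_{F_\infty}$ is $\langle\kappa,\log\tau\rangle$.

The canonical path to $X$ becomes the unique path fixed by $g$. Since $g$ fixes the roots of $X$, this path and $\gamma$ have the same image among the paths in $\mathbf G_m$. Hence they differ by an element of the abelian group $\exp\langle\mathbf e_1,\dots,\mathbf e_m\rangle$. For $\tau\in G_{H_\infty}$, the loop relating $\gamma$ and $\tau\gamma$ lies in this same group, and $\tau$ acts trivially on $\Pi$. So both paths give the same loop, and $\langle\Li_m^{\mathcal M}(X),\log\tau\rangle=\pm\widetilde\chi_X(\tau)/(m-1)!$.
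\end{proof}

\subsection{Proof of Theorems \ref{thm.R}(a) and \ref{thm.c}(a)}

We keep the notation of \S\ref{sub.ell}. Represent $\ch\,\Psi(\xi)$ by a cocycle $c:G_F\to\Q_\ell(m)$. After subtracting a coboundary we may assume $c(g)=0$. On $G_{F_\infty}$ the cocycle is a homomorphism with $c(g\tau g^{-1})=\chi(g)^mc(\tau)$. By Lemma \ref{lem.real}, its reduction modulo $\Z_\ell$ factors through $\Gal(H_\infty/F_\infty)$, on which $g$ acts by $\chi(g)$. This reduction is thus killed by the unit $\chi(g)^m-\chi(g)$. As $G_{F_\infty}$ and $g$ generate $G_F$ topologically, $c$ has values in $\Z_\ell(m)$. This holds for all $\ell\nmid w$, so $\Psi(\xi)\in K_{2m-1}(F)[1/w]$.

By Lemma \ref{lem.real} again, $P_\z(\xi)/c_\z(\Psi\xi)$ lies in
\[
\ker\bigl(H^\times/H^{\times n}\to H_\infty^\times/H_\infty^{\times n}\bigr)=\Hom(\Gal(H_\infty/H),\mu_n).
\]
The group $\Gal(H_\infty/H)$ is an extension of a subgroup of $\Gal(F_\infty/F)$ by a subgroup of $\Gal(H_\infty/F_\infty)$. So this kernel is killed by $(g-\chi(g))(g-1)$. On the other hand, $g$ fixes $x$, and reindexing the product shows that $g$ acts on $D_{m,\z}(x)$ modulo $n$th powers by $\chi(g)^{1-m}$. It acts in the same way on $c_\z(\Psi\xi)$. By \eqref{eq.units} we conclude that
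\begin{equation}\label{eq.Pc}
P_\z(\xi)=c_\z(\Psi\xi)\quad\text{in }H^\times/H^{\times n}.
\end{equation}

Now let $n$ be any integer prime to $w$, and $r\mid n$. Grouping the factors according to $k\bmod r$ gives $D_{m,\z}(x)\equiv D_{m,\z^{n/r}}(x^{n/r})$ modulo $r$th powers. Applying this to the prime power divisors of $n$, we obtain \eqref{eq.Pc} for $n$.

Finally, the kernel of $F_n^\times/F_n^{\times n}\to H^\times/H^{\times n}$ is the image of $F^\times$. It meets the $\chi^{1-m}$-eigenspace trivially because $n$ is prime to $w_{m-1}(F)$. So $c_\z(\Psi\xi)$ is the unique lift of $P_\z(\xi)$ to that eigenspace, and all the assertions follow.\qed

\section{The rank of the Bloch group}\label{sec.rank}

\subsection{An additive equation}\label{sub.add}

Let $d=[F:\Q]$. Identify the algebra $F_\R=F\otimes\R$ with $\R^d$ by taking real and imaginary parts of embeddings, and put $\square_r=[-r,r]^d$. The exponential of $F_\R$ is injective on $\square_3$.

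Fix an integer $h\ge2$ and put $N=2h^2$. Fix $0<\rho\le1/(6h)$ so small that $\theta(t)=\log(2-e^t)$ is defined and lies in $\square_{1/3}$ for $t\in\square_\rho$. Let $\eta$ be the reciprocal of a large integer, and put $L=\eta\Z^d$. The constants in $O(\eta)$ below depend only on $F$, $h$ and $\rho$.

\begin{proposition}\label{prop.count}
For all small $\eta$ there are a number $y>0$, finite sets $\cA,\cB,\cE\subset F^\times$ carrying probability measures of full support, and elements $\alpha_\lambda,\beta_\lambda\in F^\times$ for $\lambda\in L\cap\square_2$, with the properties below. We give $\Omega=\cA^N\times\cB^N\times\cE^{2h}$ the product measure, and for $\omega=((p_i),(q_i),(e_j))\in\Omega$ we put $a=\prod p_i$, $b=\prod q_i$, $c=\prod e_j$.

\emph{(i)} The maps $\lambda\mapsto\alpha_\lambda/\alpha_0$ and $\lambda\mapsto\beta_\lambda/\beta_0$ extend to homomorphisms $L\to F^\times$.

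\emph{(ii)} Both $\alpha_\lambda a$ and $\beta_\lambda b$ are of the form $y^N\exp(\lambda+O(\eta))$, and $\cE\subset y^h\exp\square_\rho$.

\emph{(iii)} For each $t\in L\cap\square_\rho$ there is a positive measure $\nu_t$ on $\Omega$, supported on the $\omega$ for which
\begin{equation}\label{eq.add}
2\beta_\mu b-\alpha_{\mu+t}\,a=c
\end{equation}
for some $\mu\in L\cap\square_1$. Its projection to any set of fewer than $h$ coordinates is, at every point, $1+O(\eta)$ times the product measure.
\end{proposition}

The proof occupies Section \ref{sec.count}. Say that a real function on $\Omega$ has \emph{order $m$} if it is a sum of functions of at most $m$ coordinates each. We write $\E$ for expectation.

\begin{lemma}\label{lem.hoeff}
If $h=2m+1$ and $G$ has order $m$, then $\int G^2d\nu_t=(1+O(\eta))\,\E G^2$.
\end{lemma}

\begin{proof}
Split the functions on each factor of $\Omega$ into constants and functions of mean zero. This gives Hoeffding's orthogonal decomposition $G=\sum_{|I|\le m}G_I$, where $G_I$ depends only on the coordinates in $I$. By (iii),
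\[
\Bigl|\int G_IG_{I'}\,d\nu_t-\E\,G_IG_{I'}\Bigr|\le O(\eta)\,\E|G_IG_{I'}|\le O(\eta)\,\E G^2 .
\]
The number of pairs $(I,I')$ depends only on $h$.
\end{proof}

\subsection{An independence theorem}

Let $\cU$ be a small open ball about $-1$ in $F_\R$. For $X\in\cU$ put $\mathbf s(X)=\bigl(\log(-X),\log\frac{1-X}2\bigr)\in\R^{2d}$. By a \emph{symbol polynomial} we mean a real polynomial of degree at most $m$ in finitely many of the functions $\vp(X)$ and $\vp(1-X)$, with $\vp\in\Hom(F^\times,\Z)$.

\begin{theorem}\label{thm.indep}
Let $f_1,\dots,f_r$ be real-analytic functions on $\cU$. Suppose that their products $f_j\mathbf s^{\mathbf k}$ with the monomials of degree at most $m$ are linearly independent. Then there is a non-empty finite set $\Sigma\subset F\cap\cU$ with the following property. If $Q_1,\dots,Q_r$ are symbol polynomials and $\sum f_jQ_j$ vanishes on $\Sigma$, then each $Q_j$ vanishes on $\Sigma$.
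\end{theorem}

\begin{proof}
Take $h=2m+1$. The map $X(t)=-e^t/(2-e^t)$ is a local diffeomorphism at $0$, and $\mathbf s(X(t))=(t-\theta(t),-\theta(t))$. Take $\rho$ so small that $X(\square_\rho)\subset\cU$. List the functions $f_j\mathbf s^{\mathbf k}$ as $\Phi_1,\dots,\Phi_R$. They are independent on every open set, so there are rational points $t_1,\dots,t_R\in\square_\rho$ for which the matrix $(\Phi_i(X(t_l)))$ is invertible. In this proof constants may also depend on the $f_j$ and $t_l$. Apply Proposition \ref{prop.count} with a small $\eta$ such that all $t_l\in L$.

To a solution $(\mu,\omega)$ of \eqref{eq.add} with $t=t_l$ attach
\[
X=-\alpha_{\mu+t}\,a/c,\qquad\text{so that}\qquad 1-X=2\beta_\mu b/c .
\]
Let $\Sigma$ be the set of all these $X$, for $l=1,\dots,R$. Put $u=\sum_j\log(e_j/y^h)$ and $s=(\mu+t-u,\ \mu-u)$. By (ii) we have $u=\mu+\theta(t)+O(\eta)$, and so
\begin{equation}\label{eq.near}
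X=X(t)+O(\eta),\qquad s=\mathbf s(X(t))+O(\eta).
\end{equation}

By (i), $\vp(\alpha_\lambda)$ and $\vp(\beta_\lambda)$ are affine functions of $\lambda$. Substitute $(\mu+t,\mu)=s+(u,u)$. Then each of $\vp(X)$ and $\vp(1-X)$ becomes a linear form in $s$ plus a function of $\omega$ of order $1$. Consequently
\[
Q_j(X)=\sum_{|\mathbf k|\le m}s^{\mathbf k}\,Q_{j,\mathbf k}(\omega),
\]
where the $Q_{j,\mathbf k}$ are functions of order $m$ on all of $\Omega$ that do not depend on $t$ or $\mu$. List them as $T_1,\dots,T_R$, in the same order as the $\Phi_i$. Put $G_l=\sum_i\Phi_i(X(t_l))\,T_i$.

The relation $\sum f_jQ_j=0$ and \eqref{eq.near} give $G_l^2\le O(\eta^2)\sum_iT_i^2$ on the support of $\nu_{t_l}$. Integrate against $\nu_{t_l}$ and apply Lemma \ref{lem.hoeff} to both sides. This gives $\E G_l^2\le O(\eta^2)\sum_i\E T_i^2$. The $T_i$ are fixed linear combinations of the $G_l$, so
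\[
\sum_i\E T_i^2\le O(\eta^2)\sum_i\E T_i^2 .
\]
The constant is independent of $\eta$ and of the $Q_j$. For $\eta$ small enough, all $T_i$ therefore vanish.
\end{proof}

\subsection{Proof of Theorem \ref{thm.c}(b)}

\begin{lemma}\label{lem.poly}
The functions $1$ and $\LL_j(\s X)$, for $2\le j\le m$ and $\s\in\Xi_j$, satisfy the hypothesis of Theorem \ref{thm.indep}.
\end{lemma}

\begin{proof}
The functions $\log z,\Li_1(z),\dots,\Li_m(z)$ are algebraically independent over $\C$. Indeed, loops about $0$ move the initial branch of $\log z$ through $\log z+2\pi i\Z$ and fix the initial branches of the $\Li_j$. The conjugates of the loop about $1$ translate $(\Li_j)_j$ by the vectors $\bigl(-2\pi i(\log z+2\pi ik)^{j-1}/(j-1)!\bigr)_j$, $k\in\Z$, which span $\C^m$. So the values of the branches at one point are Zariski dense in $\C^{m+1}$.

A relation on $\cU$ extends to a holomorphic relation in $d$ independent variables $z_\s=\s X$, one for each embedding. Over $\C$, the $2d$ coordinates of $\mathbf s$ freely generate the polynomial ring $\mathcal R$ in the $\log(-z_\s)$ and $\Li_1(z_\s)$. Now $\LL_j(\s X)$ is a non-zero constant times $\Li_j(z_\s)+(-1)^{j-1}\Li_j(z_{\bar\s})$, plus an $\mathcal R$-linear combination of $1$ and polylogarithms of smaller weight. These leading terms are independent for $\s\in\Xi_j$. So our functions are linearly independent over $\mathcal R$.
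\end{proof}

We claim that $A_m(F)\otimes\R$ is the subspace of $\R[F\ssm\{0,1\}]$ annihilated by all the functions
\begin{equation}\label{eq.tests}
\begin{gathered}
\vp_1(X)\cdots\vp_{m-2}(X)\,\bigl(\vp(X)\vp'(1-X)-\vp'(X)\vp(1-X)\bigr),\\
\vp_1(X)\cdots\vp_{m-j}(X)\,\LL_j(\s X)\qquad(2\le j<m,\ \s\in\Xi_j).
\end{gathered}
\end{equation}
For $m=2$ this is clear. By \eqref{eq.inj}, $C_{m-1}(F)\otimes\R$ is the kernel of $\LL_{m-1}$ on $A_{m-1}(F)\otimes\R$. Moreover $A_m(F)\otimes\R$ is defined by the conditions $\iota_\vp\xi\in C_{m-1}(F)\otimes\R$, because $\R$ is flat and only finitely many $\vp$ matter on a given finite support. The claim follows by induction.

Suppose that $f(X)=\sum_{\s\in\Xi_m}c_\s\LL_m(\s X)$, with $c_\s\in\R$, vanishes on $A_m(F)$. Let $\Sigma$ be the set that Theorem \ref{thm.indep} provides for the functions of Lemma \ref{lem.poly}. By the claim and linear algebra, $f$ agrees on $\Sigma$ with a real linear combination of the functions \eqref{eq.tests}. This is a relation of the kind considered in Theorem \ref{thm.indep}, in which the coefficient of $\LL_m(\s X)$ is the constant $c_\s$. Hence all $c_\s$ vanish. So \eqref{eq.inj} is surjective and $B_m(F)$ has rank $d_m$, which is the assertion.\qed

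\section{Counting solutions}\label{sec.count}

In this section we prove Proposition \ref{prop.count}. We write $\Nm$ for the absolute norm and $\phi$ for Euler's function on ideals. A star on a sum restricts it to primitive characters of $(\OO_F/\q)^\times$, extended by zero. The symbols $\ll$ and $o(1)$ refer to $y\to\infty$, and may depend on everything chosen before $y$, including $\eta$.

\subsection{Two tools}

The first is Mitsui's prime number theorem \cite{Mi} (see also \cite{Kai}). Fix a cube $\square\subset F_\R$ of side less than $1$ with edges parallel to the axes, and fix $C>0$. For $\Nm\q\le(\log y)^C$, the number of prime elements in $y\exp\square$ that lie in a given invertible class modulo $\q$ is
\[
\frac{I(y)}{\phi(\q)}+O\bigl(y^de^{-c_0\sqrt{\log y}}\bigr).
\]
Here $c_0>0$, and $I(y)\asymp y^d/\log y$ is independent of $\q$ and of the class.

The second is a form of the large sieve.

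\begin{lemma}\label{lem.LS}
Let $\mathcal Q$ be a set of ideals with $\Nm(\q\cap\q')\le Q$ for all $\q,\q'\in\mathcal Q$. For $Y\ge1$ and complex numbers $v_x$ indexed by $x\in\OO_F\cap\square_Y$,
\[
\sum_{\q\in\mathcal Q}\ \sideset{}{^*}\sum_{\psi\bmod\q}\Bigl|\sum_xv_x\psi(x)\Bigr|^2\ll_F(Y^d+Q)\sum_x|v_x|^2 .
\]
\end{lemma}

\begin{proof}
Let $\mathfrak d$ be the different. A primitive $\psi$ is a linear combination of the additive characters $e^{2\pi i\,\mathrm{Tr}(x\vartheta)}$ with $\vartheta\in F/\mathfrak d^{-1}$ of exact annihilator $\q$. By Parseval, the coefficient vectors of the various $\psi$ are orthogonal and of length at most $1$. By Bessel's inequality we may therefore replace the $\psi$ by these additive characters. The difference of two distinct points $\vartheta$ is represented only by non-zero elements of $((\q\cap\q')\mathfrak d)^{-1}$. So the points are $\gg Q^{-1/d}$ apart in the torus $F_\R/\mathfrak d^{-1}$. The bound is now the $d$-dimensional additive large sieve \cite{Hx}.
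\end{proof}

\subsection{Choice of the sets}

Put $g(\fa)=\Nm\fa/\phi(\fa)$. Choose an even integer $W$ with
\[
\prod_{\mathfrak p\nmid W}\Bigl(1+\frac1{\Nm\mathfrak p\,(\Nm\mathfrak p-1)}\Bigr)<1+\eta^2 .
\]
Let $\mathbf b_1,\dots,\mathbf b_d$ be the standard basis of $\R^d$. By Mitsui's theorem there are $4d$ pairwise non-associate prime elements $\pi_i,\pi_i',\varpi_i,\varpi_i'\in\exp F_\R$, congruent to $1$ modulo $W$ and of norm greater than $1/\eta$, such that $\pi_i/\pi_i'$ and $\varpi_i/\varpi_i'$ lie in $\exp(\eta\mathbf b_i+\square_{\eta^2})$. We call them the \emph{auxiliary primes}. For $\lambda\in L\cap\square_2$ put
\[
\alpha_\lambda=\prod_i\pi_i^{(2+\lambda_i)/\eta}(\pi_i')^{(2-\lambda_i)/\eta},\qquad
\beta_\lambda=\prod_i\varpi_i^{(2+\lambda_i)/\eta}(\varpi_i')^{(2-\lambda_i)/\eta}.
\]
These are algebraic integers satisfying (i). We take the $\varpi_i,\varpi_i'$ so large that $\Nm\beta_0>2^N\Nm\alpha_0$.

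Write $\alpha_0=e^{Na_0}$ and $\beta_0=e^{Nb_0}$. For large $y$, let $\cA$ and $\cB$ be the sets of prime elements $\equiv1\bmod W$ in $y\exp(-a_0+\square_\eta)$ and $y\exp(-b_0+\square_\eta)$, with the uniform measures. Then the first half of (ii) holds. The norms of the elements of $\cA$ exceed those of $\cB$, so $\alpha_\lambda a$ and $2\beta_\mu b$ are always coprime.

Put $z=y^d$. For a character $\psi$, let $S(\psi)$ be the larger of the absolute values of its means over $\cA$ and $\cB$. A product of $j$ independent elements of $\cA$, or of $\cB$, takes any given value with probability $\ll(\log z/z)^j$. So, for fixed $j$, Lemma \ref{lem.LS} gives
\begin{equation}\label{eq.LS}
\sum_{\q\in\mathcal Q}\ \sideset{}{^*}\sum_{\psi\bmod\q}S(\psi)^{2j}\ll(\log z)^j\,(1+Qz^{-j}).
\end{equation}

Let $\cE_0$ be the set of all integers $e\equiv1\bmod W$ in $y^h\exp\square_\rho$, with probability proportional to $1/\Nm e$. The points of an ideal $\fa$ are $\gg(\Nm\fa)^{1/d}$ apart, and $e\ne0$. Hence
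\begin{equation}\label{eq.div}
\Pb(\fa\mid e)\ll1/\Nm\fa\qquad\text{uniformly in }\fa .
\end{equation}
For fixed $\fa$ prime to $W$, this probability tends to $1/\Nm\fa$. Now $g(e)$ is the sum of $1/\phi(\fa)$ over the square-free $\fa\mid e$. By dominated convergence, $\E\,g(e)<1+\eta^2$ for large $y$.

\subsection{The non-principal characters}

Put $J=N-h+1$ and
\[
\Theta(c')=\sum_{\q\mid c',\ \q\ne\OO_F}\ \sideset{}{^*}\sum_{\psi\bmod\q}S(\psi)^{2J}.
\]

\begin{lemma}\label{lem.Theta}
There is a subset $\cE_1\subset\cE_0$ of probability $1-o(1)$ with the following property. Let $c'$ be a product of $2h-1$ factors. Suppose that fewer than $h$ of them are fixed elements of $\cE_1$, and that the others are independent random elements of $\cE_0$. Then $\E\,\Theta(c')\ll(\log z)^{-2}$, uniformly in the fixed factors.
\end{lemma}

\begin{proof}
Only conductors prime to $W$ occur, and we consider no others. Put $Q_0=z^{h(h-1)+1}$.

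\emph{Conductors of norm greater than $Q_0$.} Let $r$ be the product of the fixed factors, so $\Nm r\ll z^{h(h-1)}$. Write $\q=\mathfrak g\q'$ with $\mathfrak g=(\q,r)$. If $\q\mid c'$, then $\Nm\q\ll z^{N-h}$ and $\q'\mid c'/r$. By \eqref{eq.div} and the divisor bound, this has probability at most $z^{o(1)}/\Nm\q'$.

Fix $\mathfrak g$ and a dyadic range $Q'<\Nm\q'\le2Q'$. There are $z^{o(1)}$ choices, and for each of them $Q'\gg z$ and $Q'\,\Nm\mathfrak g\ll z^{N-h}$. Apply \eqref{eq.LS} with $j=J$ and $Q=4Q'^2\,\Nm\mathfrak g$. The contribution is
\[
\ll z^{o(1)}\bigl(1/Q'+Q'\,\Nm\mathfrak g\;z^{-J}\bigr)\ll z^{-1+o(1)}.
\]

\emph{Conductors of norm at most $Q_0$.} Put $j_0=2h(h-1)+2$, so that $j_0<J$. By \eqref{eq.LS} with $Q=Q_0^2$, the sum of $S(\psi)^{2j_0}$ over these characters is $\ll(\log z)^{j_0}$. Call a non-trivial one \emph{exceptional} if $S(\psi)>(\log z)^{-j_0}$. The others contribute $\ll(\log z)^{-j_0}$ to $\Theta(c')$.

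There are $\ll(\log z)^{j_0+2j_0^2}$ exceptional characters. By Mitsui's theorem modulo $W\q$, their conductors have norm larger than any fixed power of $\log z$ once $y$ is large. Let $\cE_1$ consist of the $e$ with $\Nm(e,\q)<(\Nm\q)^{1/2h}$ for every exceptional conductor $\q$. For one $\q$, the condition fails with probability $\ll(\Nm\q)^{-1/4h}$, by \eqref{eq.div} and the divisor bound. Hence $\Pb(e\notin\cE_1)\ll(\log z)^{-C}$ for every $C$.

If an exceptional conductor divides $c'$, then some factor of $c'$ lies outside $\cE_1$, and it must be a random one. So the expected contribution of the exceptional characters is also $\ll(\log z)^{-C}$ for every $C$.
\end{proof}

Let $\cE$ consist of the $e\in\cE_1$ that satisfy $g(e)\le1+\eta$ and are prime to the auxiliary primes and to all elements of $\cA\cup\cB$. Give it the conditional measure. The first condition fails with probability at most $\eta$, by Markov's inequality. The second fails with probability at most $4d\eta+o(1)$, and the third with probability $\ll1/\log z$. So for large $y$, and $e$ random in $\cE_0$,
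\begin{equation}\label{eq.bad}
\Pb(e\notin\cE)=O(\eta),\qquad\E\bigl[g(e)1_{e\notin\cE}\bigr]\le\eta^2+\Pb(e\notin\cE)=O(\eta).
\end{equation}

\subsection{Proof of Proposition \ref{prop.count}}

Only (iii) remains. Put
\[
T=(2\rho/\eta)^d\,|\cA|^N|\cB|^N\Bigl(\sum_{e\in\cE}1/\Nm e\Bigr)^{2h-1},
\]
and let $T\nu_t(\omega)$ be the number of $\mu\in L\cap\square_1$ satisfying \eqref{eq.add}. Fix the values of fewer than $h$ coordinates, and let $P_0$ be their probability under the product measure. We must show that the number of solutions $(\mu,\omega)$ with these values is $(1+O(\eta))TP_0$. By symmetry we may assume that $e_{2h-1}$ and $e_{2h}$ are not fixed.

First allow $e_{2h}$ to range over all of $\cE_0$, and put $c'=e_1\cdots e_{2h-1}$. Both $c'$ and the left side of \eqref{eq.add} are $\equiv1\bmod W$. So a suitable $e_{2h}$ exists exactly when $c'$ divides the left side and the quotient lies in $y^h\exp\square_\rho$. The quotient is
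\[
y^h\exp\Bigl(\mu+\theta(t)-\sum_{j<2h}\log(e_j/y^h)+O(\eta)\Bigr).
\]
Hence there are sets $\mathcal M^-\subset\mathcal M^+\subset L\cap\square_1$ such that the condition on the quotient holds for $\mu\in\mathcal M^-$ and fails for $\mu\notin\mathcal M^+$. They depend only on $t$ and $e_1,\dots,e_{2h-1}$, and each has $(2\rho/\eta)^d(1+O(\eta))$ elements.

Let $P(c',\mu)$ be the probability, over the free $p_i$ and $q_i$, that $c'$ divides $2\beta_\mu b-\alpha_{\mu+t}a$. The number of solutions, divided by $TP_0$, lies between the two quantities
\begin{equation}\label{eq.sand}
\E\Bigl[(\eta/2\rho)^d\sum_{\mu\in\mathcal M^\pm}\Nm c'\;P(c',\mu)\Bigr],
\end{equation}
where the expectation is over the free factors of $c'$ in $\cE$.

Since $\alpha_{\mu+t}a$ and $2\beta_\mu b$ are coprime, they can be congruent modulo $c'$ only if both are invertible. Orthogonality gives
\[
\phi(c')P(c',\mu)=\sum_{\psi\bmod c'}\E\,\psi(\alpha_{\mu+t}a)\cdot\overline{\E\,\psi(2\beta_\mu b)} .
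\]
The principal character contributes a number $\delta\in[0,1]$, and $\delta=1$ if all factors of $c'$ lie in $\cE$. Each of $a$ and $b$ has at least $J$ free factors, so any other $\psi$ contributes at most $S(\psi)^{2J}$ in absolute value. Only boundedly many elements of $\cA\cup\cB$ divide $c'$, so passing to the primitive character changes $S(\psi)$ by $\ll\log z/z$. As $\phi(c')(\log z/z)^{2J}\ll1/z$ and $g(c')\ll\log z$, we get
\begin{equation}\label{eq.P}
\bigl|\Nm c'\;P(c',\mu)-\delta\,g(c')\bigr|\ll(\Theta(c')+1/z)\log z .
\end{equation}
This holds for any product $c'$ of $2h-1$ elements of $\cE_0$. If they all lie in $\cE$, then $\delta g(c')=1+O(\eta)$. By Lemma \ref{lem.Theta} and \eqref{eq.bad}, the right side of \eqref{eq.P} has mean $o(1)$. So both quantities \eqref{eq.sand} are $1+O(\eta)$ for large $y$.

It remains to remove the solutions with $e_{2h}\in\cE_0\ssm\cE$. To bound their number, allow $e_{2h-1}$ to range over $\cE_0$, and repeat the argument with $c'=e_1\cdots e_{2h-2}e_{2h}$. Now $\delta g(c')\le(1+O(\eta))g(e_{2h})$. By \eqref{eq.P} and Lemma \ref{lem.Theta}, the number of these solutions divided by $TP_0$ is at most
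\[
(1+O(\eta))\,\E\bigl[g(e)1_{e\notin\cE}\bigr]+o(1).
\]
By \eqref{eq.bad} this is $O(\eta)$ for large $y$.\qed

\section{Units}\label{sec.units}

Throughout this section $\ell\nmid w$, and $K=K_{2m-1}(F)\otimes\Z_\ell\simeq\Z_\ell^{d_m}$.

\subsection{An eigenspace computation}

\begin{lemma}\label{lem.herb}
Let $\ell\mid n$, and suppose that the $\ell$-Sylow subgroup $C$ of $\Gal(F_n/F)$ is cyclic. Put $U=(\OO_n^\times\otimes\Z_\ell)^\circ$. Then $\dim(U/\ell U)^C\ge d_m$, with equality if and only if the norm $U\to U^C$ is surjective. In that case $U$ is free of rank $d_m$ over $\Z_\ell[C]$.
\end{lemma}

\begin{proof}
Modulo $\ell$, the character $\chi^{1-m}$ is neither $\chi$ nor trivial. The first fact shows that $U$ is torsion-free. By Dirichlet's theorem, $(\OO_n^\times\otimes\Q)\oplus\Q$ is the permutation representation on the infinite places. Since $\chi^{1-m}$ is even exactly for odd $m$, the second fact then gives $U\otimes\Q_\ell\simeq\Q_\ell[C]^{d_m}$. So $U^C$ has rank $d_m$, and the Herbrand quotient of $U$ is $1$. The first assertion now follows from the exact sequence
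\[
0\to U^C/\ell\to(U/\ell U)^C\to H^1(C,U)[\ell]\to0 .
\]
In the case of equality $U$ is cohomologically trivial and $\Z_\ell$-free, and hence free over $\Z_\ell[C]$.
\end{proof}

We also use Soul\'e's construction \cite{So}. Let $u_k\in\OO_{\ell^k}^\times\otimes\Z_\ell$ be compatible under norms. By the projection formula, the corestrictions to $F$ of the classes $u_k\otimes\z_k^{\otimes(m-1)}$ are compatible. By \eqref{eq.QL} they define an element $\kappa\in K$, and
\begin{equation}\label{eq.soule}
c_{\z_k}(\kappa)=\prod_{\s\in\Gal(F_{\ell^k}/F)}\s(u_k)^{\chi(\s)^{m-1}} .
\end{equation}

\subsection{Proof of Theorem \ref{thm.range}}

Let $n=\ell^k$. By Theorem \ref{thm.c} and the injectivity of $c_\z$, the map $R_\z$ is injective if and only if $\ell\nmid I_m(F)$. It then has the same image as $c_\z$, and this image is isomorphic to $(\Z/n)^{d_m}$. So we must show that $c_\z(K)=V_n$ for all $k$ if and only if all the norms $U_k\to U_1$ are surjective.

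Suppose that $c_\z(K)=V_n$. The $\ell$-torsion of $V_n$ is isomorphic to $(U_k/\ell U_k)^C$, where $C=\Gal(F_n/F_\ell)$. This space therefore has dimension $d_m$, and Lemma \ref{lem.herb} shows that $U_k\to U_1$ is surjective.

Conversely, suppose that all the norms are surjective. By compactness every $u_1\in U_1$ belongs to a norm-compatible sequence $u_k\in U_k$. For $k=1$, formula \eqref{eq.soule} gives $u_1^{[F_\ell:F]}$. So the resulting elements $\kappa$ map onto $U_1/\ell U_1$, which has dimension $d_m$. By Nakayama's lemma they generate $K$. Then \eqref{eq.soule} shows that $c_\z(K)\subset V_n$ for all $k$. By Lemma \ref{lem.herb}, $U_k$ is free of rank $d_m$ over $\Z_\ell[C]$. So $V_n$ has order $n^{d_m}$, and the inclusion is an equality.

Now suppose that $\ell\nmid|K_{2m-2}(\OO_F)|$. The ring $\OO_F[1/\ell]$ has $\ell$-cohomological dimension $2$. So \eqref{eq.QL} gives
\[
H^2(\OO_F[1/\ell],\mu_\ell^{\otimes m})=0,\qquad K/n=H^1(\OO_F[1/\ell],\mu_n^{\otimes m}).
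\]
Corestriction identifies the first group with the coinvariants of $H^2(\OO_n[1/\ell],\mu_\ell^{\otimes m})$. By Nakayama's lemma, $H^2(\OO_n[1/\ell],\mu_\ell)^\circ=0$. The exact sequence
\[
0\to\Pic(\OO_n[1/\ell])/\ell\to H^2(\OO_n[1/\ell],\mu_\ell)\to\bigoplus_{v\mid\ell}\Z/\ell\to\Z/\ell\to0,
\]
in which $(\Z/\ell)^\circ=0$, shows that $(\Pic(\OO_n[1/\ell])\otimes\Z_\ell)^\circ$ and $(\bigoplus_{v\mid\ell}\Z_\ell)^\circ$ vanish. The Kummer sequence then gives $H^1(\OO_n[1/\ell],\mu_n)^\circ=U_k/n$. Taking eigenspaces and using \S\ref{sub.c}, we find $c_\z(K)=V_n$ for all $k$. So the norms are surjective. The value of $M_{F,m}$ is justified in the next subsection.\qed

\subsection{Proof of Theorem \ref{thm.R}(b)}

Let $n$ be prime to $w\,I_m(F)\,|K_{2m-2}(\OO_F)|$. Then $\Psi$ is bijective modulo $n$, so $R_\z$ is injective. Let $r=\ell^k$ exactly divide $n$. Modulo $r$th powers, the image of $R_\z$ is the image of $V_r$, by Theorem \ref{thm.range}. By the Chinese remainder theorem, the image of $R_\z$ lies in $V_n$.

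If no prime factor of $n$ is $\equiv1\bmod\ell$, then $\Gal(F_n/F_r)$ has order prime to $\ell$. Its invariants in $\OO_n^\times/\OO_n^{\times r}$ are then $\OO_r^\times/\OO_r^{\times r}$. So the $\ell$-part of $V_n$ is $V_r$, which gives the last assertion.\qed

\section{Three counterexamples}\label{sec.no}

\subsection{Proof of Theorem \ref{thm.no}(a)}

Choose $u\in U_1$ that is not an $\ell$th power. By Chebotarev's theorem there are infinitely many degree one primes $\mathfrak Q$ of $F_\ell$ modulo which $u$ is not an $\ell$th power. Take one whose residue characteristic $q$ is prime to $M_{F,m}$ and unramified in $F_\ell$. Then $q\equiv1\bmod\ell$, and $\mathfrak Q$ is totally ramified of degree $q-1$ in $F_n$, where $n=\ell q$.

In the notation of Lemma \ref{lem.herb} we have $U^C=U_1$. The group $C$ is non-trivial and acts trivially on the residue field above $\mathfrak Q$. So every norm from $U$ is an $\ell$th power in that field, and $u$ is not a norm. By the lemma, the $\ell$-part $(U/\ell U)^C$ of $V_n$ has dimension greater than $d_m$. The $\ell$-part of the image of $R_\z$ has dimension $d_m$.\qed

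\subsection{Proof of Theorem \ref{thm.no}(b)}

Let $F=\Q(\sqrt{-2})$, $m=6$ and $n=13$, which is prime to $w$. Embed $\overline F$ in $\overline\Q_3$ so that $\sqrt{-2}\in\Z_3$ reduces to $1$, and $\z$ reduces to an element of $\F_{27}$ with $\z^3=\z+1$. Such an element has order $13$. We show that every value of $R_\z$ is a $13$th power in $E=\Q_3(3^{1/13},\z)$, but that some value of $c_\z$ is not. By Theorem \ref{thm.c} this proves the assertion.

The group $\Z_3^\times$ is uniquely $13$-divisible. So the homomorphism $X\mapsto x$ can be chosen with values in $\Q_3(3^{1/13})$, whose residue field is $\F_3$. Then $H\subset E$. Principal units of $E$ are $13$th powers, and $\sum_kk^5\equiv\sum_kk^6\equiv0\bmod13$. Hence $D_{6,\z}(x)$ is a $13$th power if $|x|\ne1$. If $|x|=1$, then it equals $D_{6,\z}(\pm1)$ up to a principal unit. The substitution $k\mapsto-k$ shows that $D_{6,\z}(\pm1)$ is its own inverse modulo $13$th powers, so it is a $13$th power too. This proves the claim about $R_\z$.

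Let $\epsilon$ be a primitive $8$th root of unity with $\epsilon+\epsilon^3=\sqrt{-2}$. The units
\[
u_k=(1+(-1)^k\epsilon\z_k)(1+(-1)^k\epsilon^3\z_k)=1+(-1)^k\sqrt{-2}\,\z_k-\z_k^2
\]
are norm-compatible, since $\epsilon^{13}=-\epsilon$. By \eqref{eq.soule}, the image of $c_\z$ contains a unit whose reduction is $\prod_{a=1}^{12}(1-\z^a-\z^{2a})^{a^5}\in\F_{27}^\times$. By Frobenius, the factors for $a$ and $3a$ agree up to sign. For the orbit representatives $a=1,2,4,7$ one computes
\[
1-\z^a-\z^{2a}=\z^7,\ \z^6,\ -\z^3,\ \z^2,\qquad a^5\equiv1,\ 6,\ 10,\ 11\pmod{13}.
\]
The product is therefore $\pm\z^{3\cdot95}=\pm\z^{12}$. The only $13$th powers in $\F_{27}^\times$ are $\pm1$.\qed

\subsection{Proof of Theorem \ref{thm.no}(c)}

Let $F=\Q(\sqrt{-771})$ and $n=3^k$, so that $F_n=\Q(\sqrt{257},\z)$. This field has a single prime above $3$, generated by $1-\z$. Let $\Cl_k$ be the part of its $3$-class group on which $\Gal(F_3/\Q)$ acts by the character of $\Q(\sqrt{257})$. It is a summand of the $3$-class group of a layer of the cyclotomic $\Z_3$-extension of $\Q(\sqrt{257})$. That quadratic field has class number $3$, so $\Cl_1\ne0$. Kraft and Schoof \cite{KrS} verified Greenberg's conjecture at $3$ for the real quadratic fields of conductor $f<10000$ with $f\not\equiv1\bmod3$. So the orders of the $\Cl_k$ are bounded.

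Let $\Gamma=1+3\Z_3$ be the group of the cyclotomic $\Z_3$-extension of $\Q$. Let $\gamma$ be the generator $4$, and put $\Lambda=\Z_3[[\Gamma]]$. For a finitely generated $\Lambda$-module $Y$, let $\mathcal H^i(Y)$ be the minus part of $H^i(\OO_F[1/3],Y(2))$ under $\Gal(F/\Q)$. These groups are computed by tensoring a perfect complex of $\Lambda$-modules with $Y$ \cite[Proposition 1.6.5]{FK}. We have $\mathcal H^i(\F_3)=0$ for $i\ne1,2$. So the complex may be taken to be a map $\partial:\Lambda^a\to\Lambda^b$, placed in degrees $1$ and $2$. Let $\mathfrak X$ be its cokernel.

Put $\Lambda_k=\Lambda/(\gamma^{n/3}-4^{-n/3})$. The module $\Lambda_k(2)$ is $\Z_3[\Gamma/\Gamma^{n/3}](1)$ twisted by the character of $\Q(\sqrt{-3})$. By Shapiro's lemma and Kummer theory,
\[
\mathfrak X\otimes_\Lambda\Lambda_k=\mathcal H^2(\Lambda_k)=\Cl_k .
\]
Hence $\mathfrak X$ is finite and non-zero, and $\mathfrak X=\Cl_k$ for large $k$. Choose $v\in\Lambda^b$ whose class in $\mathfrak X$ is non-zero and fixed by $\gamma$, and write $(\gamma-1)v=\partial u$. Then $u$ modulo $\gamma-1$ is an element $\kappa$ of $\mathcal H^1(\Z_3)\subset K_3(F)\otimes\Z_3$.

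Restriction to $F_n$ is induced by the map $\Z/n\to\Lambda_k/n$ that sends $1$ to $\nu=(\gamma^{n/3}-1)/(\gamma-1)$. So $c_\z(\kappa)$ corresponds, up to an invertible scalar, to $\nu u\in\mathcal H^1(\Lambda_k/n)$. Let $\varepsilon\in F_n^\times$ represent $c_\z(\kappa)$, and write $(\varepsilon)=\fa^n$ away from $3$. The class of $\fa$ is, up to sign, the image of $c_\z(\kappa)$ under the Bockstein map $\mathcal H^1(\Lambda_k/n)\to\mathcal H^2(\Lambda_k)$. In $\Lambda_k^b$ we have
\[
\frac1n\,\partial(\nu u)=\frac{4^{-n/3}-1}n\;v,
\]
and the coefficient is a $3$-adic unit. So the class of $\fa$ is a non-zero element of $\Cl_k$ for all large $k$.

Now fix a finite set $S$. Primes not above $3$ are unramified and finitely decomposed in the tower. So there is a $k_0$ such that the primes of $F_n$ above $S$ and prime to $3$ are extended from $F_{3^{k_0}}$, for all $k\ge k_0$. We may also assume that the norms $\Cl_k\to\Cl_{k_0}$ are isomorphisms. Extension followed by norm is multiplication by $3^{k-k_0}$. Hence the extension map $\Cl_{k_0}\to\Cl_k$ is zero for large $k$. For such $k$ the ideal $\fa$ cannot be supported above $S$, so $\varepsilon$ is not an $S$-unit.\qed

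\end{document}
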